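\documentclass{article}
\usepackage{amsmath,amssymb,theorem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theorembodyfont{\upshape}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newenvironment{pf}{\begin{trivlist}\item[]{\sc Proof.}}%
  {\nolinebreak $\Box$ \end{trivlist}}

\newcommand{\cc}{\mathbb C}
\newcommand{\qq}{\mathbb Q}
\newcommand{\pp}{\mathbb P}
\newcommand{\XX}{\mathbf X}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\renewcommand{\O}{\mathcal O}
\newcommand{\del}{\partial}
\newcommand{\vir}{{\rm vir}}
\DeclareMathOperator{\Crit}{\bf Crit}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\gr}{gr}
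\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\cok}{cok}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\spf}{Spf}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator*{\holim}{holim}

\title{A Hodge Theorem for Donaldson-Thomas Type Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
Behrend's theorem expresses a Donaldson-Thomas type invariant as a weighted Euler characteristic. On a proper oriented $(-1)$-shifted symplectic derived scheme, each side of this formula is an alternating sum: one comes from coherent cohomology, the other from the perverse sheaf of vanishing cycles. We show that the two sums agree term by term. This gives a Hodge theorem for moduli spaces of sheaves on Calabi-Yau threefolds and for proper Lagrangian intersections, with arbitrary singularities. We also obtain a vanishing theorem of Kodaira type, and identify $K$-theoretic with Hodge-theoretic refined invariants.
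\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

\subsubsection*{Donaldson-Thomas type invariants}

Let $X$ be a proper embeddable scheme with a symmetric obstruction theory. Behrend \cite{Beh} defined a constructible function $\nu_X$ and proved that
\begin{equation}\label{behrend}
\#^\vir(X)=\chi(X,\nu_X)\,.
\end{equation}
He also treated certain Deligne-Mumford stacks. Maulik and Treumann \cite{MT} extended the formula to all projective Deligne-Mumford stacks, and Kiem-Li \cite{KL} and Jiang \cite{Jiang} allowed semi-perfect obstruction theories. Each of these extensions is again an equality of two numbers.

The spaces for which (\ref{behrend}) was designed have more structure. They are truncations of $(-1)$-shifted symplectic derived schemes $\XX$ \cite{PTVV}. An {\em orientation} of $\XX$ is a square root $K^{1/2}$ of the line bundle $K=\det L_\XX$. It determines a perverse sheaf $\cP$ on $X$, glued from sheaves of vanishing cycles, whose stalks have Euler characteristic $\nu_X$ \cite{BBDJS,KL}. Together with the virtual Riemann-Roch theorem \cite{FG}, this gives
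\begin{align*}
\#^\vir(X)&=\sum_k(-1)^k\dim H^k(\XX,K^{1/2})\,,\\
\chi(X,\nu_X)&=\sum_k(-1)^k\dim H^k(X,\cP)\,.
\end{align*}

\subsubsection*{Betti numbers}

Our main result, Theorem~\ref{main}, says that Behrend's formula holds before the alternating sum is taken:
\begin{equation}\label{hodge}
\dim H^k(\XX,K^{1/2})=\dim H^k(X,\cP)\qquad\text{for every }k\,.
\end{equation}
Here $X$ is any proper scheme, embeddable or not, or any proper Deligne-Mumford stack with projective coarse moduli space. More precisely, we construct a filtration on $H^k(\XX,K^{1/2})$ whose graded pieces are the Hodge pieces $H^k_p$, $p\in\qq$, of $H^k(X,\cP)$. As for the spectrum of a singularity, the fractional part of $p$ records an eigenvalue of monodromy.

For the shifted cotangent bundle of a smooth variety, (\ref{behrend}) is the Gau\ss-Bonnet theorem, while (\ref{hodge}) is Hodge's formula $b_k=\sum_{p+q=k}h^{p,q}$. In general, the theorem and its proof have these consequences:

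\smallskip\noindent$\bullet$
The Betti numbers of $\cP$ depend only on $\XX$ and $K^{1/2}$, and not on the symplectic form.

\smallskip\noindent$\bullet$
If two smooth Lagrangians $Y$, $Z$ in a symplectic variety have proper intersection, the groups $\Ext^k(K_Y^{1/2},K_Z^{1/2})$ are computed by vanishing cycles (Corollary~\ref{lagr}).

\smallskip\noindent$\bullet$
We have $H^k(\XX,K^{1/2}\otimes A)=0$ for $k>0$, if $A$ is ample (Corollary~\ref{kodaira}).

\smallskip\noindent$\bullet$
If $\cc^\ast$ acts and scales the symplectic form by a character $\kappa$, then $H^k(\XX,K^{1/2})$ has character $\sum_p\dim H^k_p\,\kappa^{-p}$ (Corollary~\ref{torus}). So the $K$-theoretic invariant of Nekrasov and Okounkov \cite{NO} is the $\chi_y$-genus of $\cP$.

\smallskip
We assume more than Behrend does. The derived structure and the orientation are needed to state (\ref{hodge}). The symplectic form is needed for it to be true: Example~\ref{fail} is a derived scheme with symmetric obstruction theory for which (\ref{hodge}) fails.

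\subsubsection*{Known cases}

Suppose $\XX$ is the critical locus of a single function on a smooth quasi-projective variety. Then (\ref{hodge}) is the theorem of Barannikov and Kontsevich, with proofs by Sabbah \cite{Sab} and Ogus-Vologodsky \cite{OV}; see also \cite{SabSai}. Mochizuki \cite{Moc} extended it to K\"ahler manifolds. For Lagrangian intersections, degeneration statements of this kind go back to Behrend-Fantechi \cite{BF} and Kapustin-Rozansky \cite{KR}, and Mladenov \cite{Mla} studied smooth intersections.

Pridham \cite{Pri} constructed quantizations of $K^{1/2}$ in general. For Lagrangian intersections, Gunningham and Safronov \cite{GS} identified the quantization with $\cP$ after inverting $\hbar$, which bounds the right side of (\ref{hodge}) by the left. The comparison of refined invariants is suggested in \cite{NO}, and has been approached by torus localization in unpublished work of Maulik and in \cite{Des}. We know of no earlier proof of (\ref{hodge}) for general singular spaces without a global potential.

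\subsubsection*{Microlocal geometry}

Behrend embeds $X$ into a smooth scheme $M$ and recognizes the obstruction cone in $\Omega_M$ as the characteristic cycle of $\nu_X$. We replace this equality of cycles by an isomorphism of modules.

Locally, $\XX$ is the intersection of the zero section of $\Omega_M$ with a smooth formal Lagrangian $L$, and $K^{1/2}$ extends to a line bundle $S$ on $L$. View $\cP$ as a $\cD_M$-module with Hodge filtration $F$. We construct a lattice $\cN\subset\cP((\hbar))$ with $\cN/\hbar\cN=S$, whose leading terms are given by $F$. Thus $S$ degenerates to $\gr^F\cP$. Saito's strictness theorem then shows that no cohomology is gained in this degeneration.

The link between such lattices and the Hodge filtration is due to Varchenko and Scherk-Steenbrink \cite{SS} for isolated singularities, and to Saito \cite{Sa88,Sa94} in general. Sabbah \cite{Sab} deduced degeneration from Saito's theory. Our contribution is to globalize this method. We construct a compatible system of Lagrangians over a \v Cech cover, and show that $\cN$ depends only on $L$. Being subsheaves, the lattices then glue without any higher homotopies.

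\subsubsection*{Conventions}

The ground field is $\cc$. Throughout, $\XX$ is a derived Deligne-Mumford stack with a $(-1)$-shifted symplectic form $\omega$ and an orientation $K^{1/2}$. Its truncation $X$ is separated and of finite type. Square roots of a given line bundle extend uniquely over nilpotent and derived thickenings, so it suffices to give $K^{1/2}$ on $X_{\rm red}$. We call $X$ {\bf complete} if it is a proper scheme, or a proper stack with projective coarse moduli space.

Sheaves other than perverse sheaves are taken in the \'etale topology. For commuting operators $\xi_1,\ldots,\xi_m$ on a module $N$, the Koszul complex $\Kos(\xi;N)$ has $N\otimes\Lambda^j\cc^m$ in degree $-j$. The homotopy limit of a diagram of complexes of vector spaces is the standard product total complex. This construction is exact and commutes with products.

\section{Symplectic derived schemes}

\subsection{Charts}

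Let $U$ be a smooth affine scheme with \'etale coordinates $u_1,\ldots,u_n$, let $R$ be an Artinian local $\cc$-algebra, and let $G\in\O(U)\otimes R$. The derived critical locus $\Crit(G)$ is the spectrum of
$$A_G=(\O(U)\otimes R)[y_1,\ldots,y_n]\,,\qquad \deg y_i=-1\,,\quad \delta y_i=\del G/\del u_i\,.$$
Regarding $y_i$ as $\del/\del u_i$, we get an identification, independent of coordinates,
\begin{equation}\label{det}
\det L_{A_G/R}=(\Omega^n_U)^{\otimes2}\otimes A_G\,.
\end{equation}
For a derived $R$-algebra $A$, let $E(A/R)$ be the fibre of $d:A\to L_{A/R}$. The pair $\theta_G=(G,\sum y_i\,du_i)$ is a $0$-cocycle of $E(A_G/R)$. Its de~Rham differential is the standard symplectic form.

\begin{defn}
Let $W\to X$ be \'etale, with $W$ affine. A {\bf chart} on $W$ consists of $U$ as above, a function $f\in\O(U)$, a symplectic equivalence $\XX|_W\simeq\Crit(f)$, and an isomorphism $K^{1/2}\cong\Omega^n_U\otimes A_f$ whose square is (\ref{det}). We require $f$ to vanish on $W_{\rm red}$.
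\end{defn}

By the Darboux theorem \cite[Theorem 5.18]{BBJ}, $X$ has a finite affine \'etale cover $X_i\to X$ with charts $(U_i,f_i)$. After adding squares of new variables, all $U_i$ have the same even dimension $n$, and no $f_i$ vanishes on a component of $U_i$. From now on, all charts have these properties. \'Etale algebras lift along ring surjections, so a chart on $W$ induces one on every affine \'etale $W'\to W$.

The following lemma is known; see \cite[Section 5]{BBJ} and \cite{KPS}.

\begin{lem}
There is a global section $\theta$ of $E(\O_\XX/\cc)$ which is equivalent to $\theta_f$ on every chart.
\end{lem}
\begin{pf}
The complex $E$ is the quotient of the Hodge-completed de~Rham complex by its subcomplex $F^2$, and $\omega$ is a $1$-cocycle of $F^2$. The de~Rham complex has no negative cohomology sheaves, and has $h^0=\cc$. So the primitives of $\omega$ in $E$, which exist on charts, form a torsor under the constant sheaf $\cc$. The condition that the function vanish on $X_{\rm red}$ selects a section of this torsor.
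\end{pf}

\subsection{Examples}

\subsubsection*{Lagrangian intersections}
The derived intersection of smooth Lagrangians $Y$, $Z$ in a symplectic variety is $(-1)$-shifted symplectic \cite{PTVV}, with $K=K_Y\otimes K_Z$. Square roots of $K_Y$ and $K_Z$ orient it.

\subsubsection*{Sheaves on Calabi-Yau threefolds}
On a projective Calabi-Yau threefold, consider stable sheaves of positive rank with fixed determinant, or stable pairs. Their derived moduli spaces are symplectic \cite{PTVV} and admit orientations \cite{NO,JU}. For a fixed Chern character without strictly semistable objects, the truncations are complete.

\section{A few facts about vanishing cycles}

\subsection{The microlocal $V$-filtration}\label{micro}

For a chart $(U,f)$ on $W$, consider the filtered $\cD_U$-module
$$\cB_f=\O_U[\hbar,\hbar^{-1}]\,e^{f/\hbar}\,,\qquad F_q\cB_f=\hbar^{-q}\O_U[\hbar]\,e^{f/\hbar}\,.$$
It is the algebraic microlocalization of the graph embedding of $\O_U$, with $\hbar=-\del_t^{-1}$ and $\hbar\del_\hbar=\del_tt$. It has an exhaustive decreasing filtration $V^\alpha$, indexed discretely by $\qq$, by $\cD_U$-submodules stable under $\hbar\del_\hbar$. Put $\cP_f^\alpha=\gr_V^\alpha\cB_f$, with the induced filtration $F$. We use the following properties \cite{Sa94}, \cite[Section 1]{MSS}:

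(i) $\hbar V^\alpha=V^{\alpha+1}$ and $e^{f/\hbar}\in V^0$,

(ii) $\hbar\del_\hbar-\alpha$ is nilpotent on $\cP_f^\alpha$,

(iii) $\bigoplus_{0\le\alpha<1}\cP_f^\alpha$ underlies the mixed Hodge module $\phi_f$ of vanishing cycles, which is supported on $W$. The summands are the generalized eigenspaces of monodromy. On each of them, $F$ is the Hodge filtration, up to a fixed shift.

By (ii), decomposition into generalized eigenspaces of $\hbar\del_\hbar$ gives $\cD_U$-linear isomorphisms $\cB_f/V^\gamma=\bigoplus_{\alpha<\gamma}\cP_f^\alpha$. We obtain the {\em expansion map}
\begin{equation}\label{expand}
\O_U[\hbar]\,e^{f/\hbar}\longrightarrow\prod_{\alpha\ge0}\cP^\alpha_f\,.
\end{equation}
Each of its components kills a power of the ideal $(\mathfrak j,\hbar)$, where $\mathfrak j$ is the ideal of $W$.

The support of $\phi_f$ is all of $W$. Indeed, by A'Campo \cite{AC} the monodromy at a critical point has Lefschetz number zero, so the Milnor fibre is not acyclic.

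\subsection{The Hodge module $\cP$}

We use the gluing theorem in the following form; see \cite[Theorem 6.9]{BBDJS}, and \cite[Section 4]{BBBJ} for stacks.

\begin{thm}[Brav-Bussi-Dupont-Joyce-Szendr\H oi]\label{glue}
There is a mixed Hodge module $\cP$ with monodromy on $X$, together with an isomorphism $\cP|_W\cong\phi_f(n/2)$ for every chart. This isomorphism changes sign with the isomorphism $K^{1/2}\cong\Omega_U^n$. It is compatible with \'etale maps $U\to U'$ which preserve the functions, the maps from the critical schemes to $X$, and the isomorphisms $K^{1/2}\cong\Omega^n$ over $W_{\rm red}$.
\end{thm}

Thus the $(\cP_f^\alpha,F)$ glue to objects $(\cP^\alpha,F)$, for all $\alpha\in\qq$, and $\hbar$ identifies $F_q\cP^\alpha$ with $F_{q-1}\cP^{\alpha+1}$.

\subsection{The filtered de Rham complex}

Choose closed embeddings $x^i:U_i\to M_i$ into affine spaces, whose first $n$ components are the coordinates of $U_i$. A {\em word} is a non-empty finite sequence $I$ of indices of our cover, with repetitions allowed. Let $X_I$ be the corresponding fibre product over $X$, which is affine, and let $M_I$ be the corresponding product of the $M_i$. The map $x_I:X_I\to M_I$ is unramified.

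An arrow $I\to J$ is an occurrence of $I$ as a subsequence of $J$. It gives projections $X_J\to X_I$ and $M_J\to M_I$. For complexes $\mathcal K_I$ on $X_I$ with transitive maps $\mathcal K_J\to\mathcal K_I|_{X_J}$, put
$$\check C(\mathcal K_I)=\holim_{I\to J}\Gamma(X_J,\mathcal K_I)\,,$$
the limit being taken over the twisted arrow category. Suppose the maps are quasi-isomorphisms and the terms are acyclic on affines. Then the $\mathcal K_I$ descend to an object of the derived category of $X$, and $\check C$ computes its cohomology.

Let $\cP_I^\alpha$ be the right $\cD_{M_I}$-module representing $\cP^\alpha$, considered as a sheaf on $X_I$. Denote the coordinate vector fields of $M_I$ by $\eta=(\eta_a)$. Take a chart $(U,f)$ on $W\to X_I$ and an extension $x:U\to M_I$ of $x_I$. The direct image along $x$ is
\begin{equation}\label{push}
\cP_I^\alpha|_W=\cok\Big(d:\Omega_U^{n-1}\otimes\cP_f^\alpha[\eta]\,e^{\eta\cdot x}\to\Omega_U^{n}\otimes\cP_f^\alpha[\eta]\,e^{\eta\cdot x}\Big)\,.
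\end{equation}
To pass to another extension $x'$, write $e^{\eta\cdot x}=e^{\eta\cdot(x-x')}e^{\eta\cdot x'}$; this makes sense because $\mathfrak j$ acts locally nilpotently. The map $\cP_J^\alpha\to\cP_I^\alpha|_{X_J}$ sets the extra variables $\eta_a$ equal to zero. These are the canonical maps, as they induce the identity on the de~Rham complex of $\cP_f^\alpha$.

Call $x$ {\em adapted} if $u_1,\ldots,u_n$ occur among its components. In this case write $\eta=(\eta',\eta'')$, where $\eta'$ corresponds to those components. The relations in (\ref{push}) eliminate $\eta'$, and
\begin{equation}\label{normal}
\cP_I^\alpha|_W=\Omega^n_U\otimes\cP_f^\alpha[\eta'']\,,\qquad
F_q\cP_I^\alpha|_W=\bigoplus_\mu\Omega^n_U\otimes F_{q-|\mu|}\cP_f^\alpha\cdot(\eta'')^\mu\,.
\end{equation}
The de~Rham complex of $\cP_I^\alpha$ is $\Kos(\eta;\cP_I^\alpha)$, with $F_q$ given by $F_{q-j}\cP_I^\alpha\otimes\Lambda^j$ in degree $-j$. Put
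$$C^\alpha=\check C\big(\Kos(\eta;\cP^\alpha_I)\big)\,.$$

\begin{prop}[Saito]\label{strict}
Let $X$ be complete. Then $\bigoplus_{0\le\alpha<1}H^k(C^\alpha)=H^k(X,\cP)\otimes\cc$. The maps $H^k(F_qC^\alpha)\to H^k(C^\alpha)$ are injective, and define the Hodge filtration up to a shift.
\end{prop}
\begin{pf}
For a scheme, this is the strictness of the proper direct image of a mixed Hodge module. On singular varieties that direct image is defined by such systems of local embeddings \cite[Section 2]{Sa88}, \cite[2.14 and Section 4]{Sa90}, \cite{Sa00}.

For a stack, let $\pi:X\to\pp$ come from a projective embedding of the coarse space. Represent $\cP$ on the spaces $M_I\times\pp$. The de~Rham complexes relative to $\pp$ glue to a filtered complex of $\pi^{-1}\cD_\pp$-modules; let $\pi_+\cP$ be its derived direct image. The projections $M_I\times\pp\to M_I$ induce filtered quasi-isomorphisms of absolute de~Rham complexes. So our complex computes $R\Gamma(\pp,\DR\pi_+\cP)$, with its filtration. \'Etale locally on $\pp$, the stack $X$ is the quotient of a finite $\pp$-scheme $Y$ by a finite group, and $\pi_+\cP$ is the invariant part of the direct image from $Y$. Hence $\pi_+\cP$ is a single filtered module. It underlies a mixed Hodge module, by \'etale descent \cite{Tub}. Now apply the first case to $\pp$.
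\end{pf}

\begin{defn}
For $p\in\qq$, the {\bf Hodge piece} of degree $p$ is $H^k_p=\gr^F_0H^k(C^{n/2-p})$.
\end{defn}

Using the isomorphisms given by $\hbar$, we have $\bigoplus_pH^k_p=\gr^FH^k(X,\cP)$.

\section{Lagrangian thickenings}

\subsection{Deformations}

Let $W\to X$ be affine \'etale and let $R$ be an Artinian local $\cc$-algebra. Denote by $\Def_W(R)$ the space of connective derived $R$-algebras $A$, endowed with a $0$-cocycle of $E(A/R)$ and an equivalence of the reduction with $(\Gamma(W,\O_\XX),\theta)$. For a complete local ring $R$, take the limit over the quotients $R/\mathfrak m^k$. Given a chart $(U,f)$, every lift $G$ of $f$ defines a point $(A_G,\theta_G)$, which we also call $\Crit(G)$.

\begin{lem}\label{fibre}
For surjections $R_1\to R_0\leftarrow R_2$ of Artinian algebras,
$$\Def_W(R_1\times_{R_0}R_2)\simeq\Def_W(R_1)\times_{\Def_W(R_0)}\Def_W(R_2)\,.$$
\end{lem}
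\begin{pf}
Connective modules, and hence connective algebras, glue along such fibre products \cite[Theorem 16.2.0.2]{Lur}. As $E(A/R)$ commutes with base change in $R$, its cocycles glue too.
\end{pf}

\begin{lem}\label{darboux}
Let $R'\to R$ be a surjection of Artinian algebras. Every lift of $\Crit(G)\in\Def_W(R)$ to $R'$ is equivalent, as a lift, to $\Crit(G')$, for some lift $G'$ of $G$.
\end{lem}
\begin{pf}
We may assume that the kernel $\mathfrak a$ is killed by the maximal ideal. Let $(A',\theta')$ be the lift. Then $A'$ is a square-zero extension of $A_G$ by the connective module $\mathfrak a\otimes A_f$. Since $U$ is smooth, $\O(U)\to A_G$ lifts to $A'$. Lift $\del G/\del u_i$ to $q_i\in\O(U)\otimes R'$. The obstruction to lifting the null-homotopy $y_i$ lies in $\mathfrak a\otimes\O(W)$. We remove it by changing $q_i$ by an element of $\mathfrak a\otimes\O(U)$. This gives a map to $A'$ from $(\O(U)\otimes R')[y]$, with $\delta y_i=q_i$. It is an equivalence, because it is one modulo $\mathfrak a$.

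In this model $E(A'/R')\to E(A_G/R)$ is surjective. So $\theta'$ is represented by a cocycle
$$\Big(G',\ \sum c_{ij}y_i\,du_j+\sum e_i\,dy_i\Big)$$
which reduces to $\theta_G$. Subtracting the coboundary of $\sum e_iy_i$, we arrange $e_i=0$. Taking the $\sum_ic_{ij}y_i$ as new generators, we arrange that $(c_{ij})$ is the identity. Neither step changes anything modulo $\mathfrak a$. The cocycle condition now reads $\delta y_j=\del G'/\del u_j$.
\end{pf}

\subsection{A compatible system}

For a word $I$ let $R_I=\cc[[\xi]]$, with one variable $\xi_a$ for each coordinate of $M_I$. For $I\to J$, the map $R_J\to R_I$ sets the extra variables equal to zero.

\begin{prop}\label{system}
There are deformations $\cX_I\in\Def_{X_I}(R_I)$, with homotopy coherent equivalences $\cX_J\otimes_{R_J}R_I\simeq\cX_I|_{X_J}$ for all $I\to J$, such that $\cX_i=\Crit(f_i+\xi\cdot x^i)$ for words of length one.
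\end{prop}
\begin{pf}
We use induction on the length of $J$. Let $\Sigma$ be a family of sets of positions in $J$, closed under taking subsets. Let $R_\Sigma$ be the quotient of $R_J$ by the monomials whose variables occupy a set of positions not in $\Sigma$. Then
$$R_{\Sigma\cup\Sigma'}=R_\Sigma\times_{R_{\Sigma\cap\Sigma'}}R_{\Sigma'}\,,$$
and the same holds modulo each power of the maximal ideal. By Lemma~\ref{fibre} and induction on $\Sigma$, we get $\Def_{X_J}(R_\Sigma)\simeq\holim_{I\in\Sigma}\Def_{X_J}(R_I)$.

Now let $\Sigma$ consist of all proper subsets. The data already constructed, restricted to $X_J$, amount to one deformation over $R_\Sigma$. All that is required of $\cX_J$ is that it lift this deformation. By Lemma~\ref{darboux}, the latter has the form $\Crit(G)$ in a chart on $X_J$. Lift $G$ to $\O(U)[[\xi]]$.
\end{pf}

\begin{defn}
A {\bf generating function} for $\cX_I$ over $W\to X_I$ is a chart $(U,f)$ on $W$ and a series
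$$G=f+\xi\cdot x+G_{\ge2}\in\O(U)[[\xi]]\,,\qquad G_{\ge2}\in(\xi)^2\,,$$
with an equivalence of deformations $\cX_I|_W\simeq\Crit(G)$. It is {\bf adapted} if $x$ is.
\end{defn}

Adapted generating functions exist over every affine \'etale $W\to X_I$. To see this, pick a letter $i$ of $I$, start with $f_i+\xi\cdot x^i$, and apply Lemma~\ref{darboux} along $R_i/\mathfrak m^2\leftarrow R_I/\mathfrak m^2\leftarrow R_I/\mathfrak m^3\leftarrow\cdots$.

Let $G$ be adapted, and write $\xi=(\xi',\xi'')$ as we did for $\eta$. The functions
\begin{equation}\label{eqs}
g_i=\frac{\del G}{\del u_i}\equiv\frac{\del f}{\del u_i}+\xi'_i\mod(\xi'')+(\xi)^2
\end{equation}
have independent differentials, so they form a regular sequence. Hence the limit of the structure sheaves of the $\cX_I\otimes R_I/\mathfrak m^k$ is an ordinary sheaf of rings $\O_{L_I}$, with
$$\O_{L_I}(W)=\O(U)[[\xi]]/(g_1,\ldots,g_n)\,.$$
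This ring is regular and $\xi$-adically complete. All its maximal ideals have height $\dim M_I$, and its quotient by $(\xi)$ is $\O(W)$. By (\ref{eqs}), the ideal $(\xi)$ is generated modulo $(\xi)^2$ by $\mathfrak j$ and $\xi''$. Therefore
\begin{equation}\label{dense}
\O(U)[\xi'']\longrightarrow\O_{L_I}(W)/(\xi)^k\quad\text{is onto, for all $k$.}
\end{equation}
Geometrically, $(\del G/\del\xi,\xi)$ immerses $L_I$ into $\Omega_{M_I}$ as a formal Lagrangian.

The orientation extends uniquely to a square root $S_I$ of $\det L_{\cX_I/R_I}$. It is an invertible $\O_{L_I}$-module. By (\ref{det}), a generating function gives an identification
\begin{equation}\label{S}
S_I|_W=\Omega^n_U\otimes\O_{L_I}\,.
\end{equation}

\begin{cor}\label{coherent}
The complex $\bar B=\check C\big(\Kos(\xi;S_I)\big)$ computes $H^\ast(\XX,K^{1/2})$.
\end{cor}
\begin{pf}
By Proposition~\ref{system} and the uniqueness of $S_I$, the diagram $S_I(X_J)\otimes^L_{R_I}\cc$ is equivalent to the diagram $R\Gamma(\XX|_{X_J},K^{1/2})$. The $S_I(X_J)$ are ordinary modules, so they form an ordinary diagram. The Koszul resolutions of $\cc$ over the $R_I$ are functorial, so they compute the derived tensor products as a diagram. Conclude by \'etale descent.
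\end{pf}

\subsection{Local structure: equivalence of generating functions}

The next lemma is a formal version of H\"ormander's equivalence of phase functions \cite[Theorem 3.1.6]{Hor}, and its proof follows his.

\begin{lem}\label{horm}
Let $G$, $G'$ be generating functions over $W$, on charts $U$, $U'$. \'Etale locally near any $w\in W$ there is an \'etale map $\Phi:U\times\spf R_I\to U'\times\spf R_I$ over $\spf R_I$, which is the identity on $L_I$ and satisfies $G'\circ\Phi=G$. The two identifications (\ref{S}) correspond under $\epsilon\,\Phi^\ast$, for a sign $\epsilon$.
\end{lem}
\begin{pf}
We first note that $G$ is intrinsic modulo $(g)^2$. Work over $R=R_I/\mathfrak m^k$, and let $Z$ be the classical truncation of $\Crit(G)$. If $Z$ has ideal $\mathfrak p$ in a smooth $R$-scheme $P$, the fibre of $\O_Z\to\tau_{\ge-1}L_{Z/R}$ is $[\O_P/\mathfrak p^2\to\Omega_{P/R}|_Z]$, functorially in $P$. The image of $\theta_G$ in this complex is $G$ modulo $\mathfrak p^2$. (This is Joyce's d-critical structure \cite{Joy}, relative to $R$.) Letting $k$ grow, we see that any map $\Psi$ extending the identity of $L_I$ satisfies $G'\circ\Psi\equiv G$ modulo $(g)^2$.

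Next we use the implicit function theorem. It applies \'etale locally at $\xi=0$, and solutions then lift uniquely to all orders in $\xi$. By the Morse lemma with parameters, each of $G$, $G'$ is the sum of $n-\dim T_wX$ squares and a function of the remaining variables, whose Hessian vanishes at $w$. So we may assume that both Hessians vanish at $w$. Then any $\Psi$ as above is \'etale at $w$, and we use it to identify the two spaces.

Now $G'=G+g^tbg$, for a symmetric matrix $b$. For a symmetric matrix $a$, Taylor's formula gives
$$G(u+ag,\xi)=G+g^t(a+aHa)g\,,$$
where $H=H(u,ag,\xi)$ is symmetric and vanishes at $w$. The implicit function theorem solves $a+aHa=b$. The map $u\mapsto u+ag$ is \'etale at $w$ and is the identity on $L_I$. Its local inverse gives $\Phi$.

Finally, $\Phi$ induces an equivalence $\Crit(G)\to\Crit(G')$ compatible with (\ref{det}). As a map of formal derived schemes it is the given one, because it is the identity on the ordinary ring $\O_{L_I}$. So $\Phi^\ast$ matches the squares of the identifications (\ref{S}).
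\end{pf}

Differentiating $G'\circ\Phi=G$ in $\xi$ shows that $x|_W$ does not depend on the generating function. Applying this to each letter of $I$, we find $x|_W=x_I$. So $x$ can be used in (\ref{push}).

\section{Microlocal geometry}

\subsection{Periods}

Put $\hat\cP_I=\prod_{\alpha\ge0}\cP_I^\alpha$, filtered by $V^\gamma=\prod_{\alpha\ge\gamma}\cP_I^\alpha$. Multiplication by $\hbar$ is injective and raises $\alpha$ by one. We let $\xi$ act as $\hbar\eta$.

Let $G$ be a generating function over $W$. After the substitution $\xi=\hbar\eta$ we have
\begin{equation}\label{expo}
e^{G/\hbar}=e^{G_{\ge2}/\hbar}\,e^{f/\hbar}\,e^{\eta\cdot x}\,,\qquad e^{G_{\ge2}/\hbar}\in1+\hbar\,\O(U)[\eta][[\hbar]]\,.
\end{equation}
So for a form $\beta\in\Omega^q(U)[[\xi,\hbar]]$, the expansion map (\ref{expand}) makes $\beta e^{G/\hbar}$ a section of $\prod_\alpha\Omega_U^q\otimes\cP_f^\alpha[\eta]e^{\eta\cdot x}$.

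\begin{defn}
Let $\beta\in\Omega^n(U)[[\xi,\hbar]]$. Its {\bf period} $\per_G(\beta)\in\hat\cP_I(W)$ is the class of $\beta e^{G/\hbar}$ in (\ref{push}). Its {\bf symbol} $\sym_G(\beta)\in S_I(W)$ is the class of $\beta|_{\hbar=0}$ in (\ref{S}).
\end{defn}

We have $\hbar\,d(\psi e^{G/\hbar})=(\hbar\,d\psi+dG\wedge\psi)e^{G/\hbar}$, where $d$ is the differential along $U$. Hence both maps factor through
$$N_G=\Omega^n(U)[[\xi,\hbar]]\big/(\hbar d+dG)\,\Omega^{n-1}(U)[[\xi,\hbar]]\,.$$
The symbol identifies $N_G/\hbar N_G$ with $S_I(W)$.

\begin{lem}\label{invariant}
For $\Phi$ and $\epsilon$ as in Lemma~\ref{horm}, we have
$$\per_{G'}(\beta)=\epsilon\per_G(\Phi^\ast\beta)\,,\qquad\sym_{G'}(\beta)=\epsilon\sym_G(\Phi^\ast\beta)\,.$$
\end{lem}
\begin{pf}
The second formula is part of Lemma~\ref{horm}. If $\Phi$ does not depend on $\xi$, the first follows from Theorem~\ref{glue}, as the $V$-filtration commutes with \'etale pullback. Pulling back by $\Phi|_{\xi=0}$, we may therefore assume that $U=U'$, that $\Phi$ is the identity modulo $\xi$, and that $\epsilon=1$.

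Then $\Phi$ is the time one flow of a vector field $v\in(\xi)\,T_U[[\xi]]$. Let $G_s$ and $\beta_s$ be the pullbacks of $G'$ and $\beta$ by the flow at time $s$. The constant term of $G_s$ is $f$, and its linear term is constant modulo $\mathfrak j$. So all $\beta_se^{G_s/\hbar}$ can be written in one presentation (\ref{push}), and each component is then polynomial in $s$. Cartan's formula gives
$$\frac{\del}{\del s}\big(\beta_se^{G_s/\hbar}\big)=d\big(\iota_v\beta_s\,e^{G_s/\hbar}\big)\,.$$
The class in (\ref{push}) is thus independent of $s$.
\end{pf}

\subsection{The fundamental lemma on periods}

Let $G$ be adapted, and write $S=S_I(W)$. Filter $N_G$ by $V^\alpha N_G=\per_G^{-1}(V^\alpha)$, and let $V^\alpha S$ be the image of $V^\alpha N_G$.

\begin{lem}\label{fund}
We have:

{\rm(i)} $\gr_V^\alpha N_G=F_0\cP_I^\alpha(W)$,

{\rm(ii)} the $V^\alpha S$ are $\O_{L_I}(W)$-submodules, and $\gr_V^\alpha S=\gr^F_0\cP_I^\alpha(W)$,

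{\rm(iii)} $V^{\alpha+1}S=(\xi)V^\alpha S$ for large $\alpha$. In particular, $V$ defines the $\xi$-adic topology on $S$, so it is separated and complete.
\end{lem}
\begin{pf}
Let $N'=\Omega^n(U)[\xi'',\hbar]$. By (\ref{dense}) and induction on the power of $\hbar$, the map $N'\to N_G/(\xi,\hbar)^kN_G$ is onto. Moreover, $(\xi,\hbar)^kN_G\subset V^kN_G$. So we can compute $\gr_VN_G$ using $N'$ alone.

Let $\beta=\sum_\mu\beta_\mu(\xi'')^\mu\in N'$. By (\ref{expo}) and (\ref{normal}), its period has the same order and the same leading term as the expansion of
$$\sum_\mu\hbar^{|\mu|}\beta_\mu e^{f/\hbar}\,(\eta'')^\mu\,.$$
The coefficient of $(\eta'')^\mu$ ranges freely over $\Omega_U^n\otimes F_{-|\mu|}\cB_f$. Comparing with (\ref{normal}) proves (i).

This description also shows that $V^\alpha N'$ is an $\O(U)[\xi'']$-module. For $k\ge\alpha$ we have $V^\alpha S=\sym(V^\alpha N')+(\xi)^kS$. By (\ref{dense}), this is an $\O_{L_I}(W)$-module. Since $\hbar N_G\cap V^\alpha N_G=\hbar V^{\alpha-1}N_G$, we get
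$$\gr_V^\alpha S=F_0\cP_I^\alpha(W)\big/\hbar F_0\cP_I^{\alpha-1}(W)=\gr_0^F\cP_I^\alpha(W)\,.$$
This proves (ii).

Summing over $\alpha$, we see that $\gr_VS$ is the graded module of the good filtration $F$ on the holonomic module $\bigoplus_{0\le\alpha<1}\cP_I^\alpha(W)$. The variables $\xi$ act as the symbols of the vector fields $\eta$. So $\gr_VS$ is finitely generated over $\O(W)[\xi]$. Its support is the characteristic variety, which is conic of pure dimension $m=\dim M_I$, and maps onto $W$ by Section~\ref{micro}. Finite generation gives $\alpha_0$ such that
\begin{equation}\label{approx}
V^{\alpha+1}S\subset(\xi)V^\alpha S+V^\gamma S\qquad\text{for all $\alpha\ge\alpha_0$ and all $\gamma$.}
\end{equation}

Let $A$ be the completion of $\O_{L_I}(W)$ at a maximal ideal. It is a domain of dimension $m$. Trivializing $S$, we obtain ideals $V^\gamma A$; let $\mathfrak b$ be their intersection. The module $\gr_VA$ has dimension $m$. It is also a finite module over $\gr_{(\xi)}(A/\mathfrak b)$, a ring of dimension $\dim A/\mathfrak b$. Hence $\mathfrak b=0$. By Chevalley's theorem, the $V^\gamma A$ tend to zero in the topology of the maximal ideal. All ideals are closed in this topology, so (\ref{approx}) gives $V^{\alpha+1}A=(\xi)V^\alpha A$. This holds at every maximal ideal, and (iii) follows.
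\end{pf}

Let $\cN_I\subset\hat\cP_I$ be the subsheaf of sections which are, \'etale locally, periods.

\begin{prop}\label{lattice}
There is a sheaf map $\sym:\cN_I\to S_I$ sending $\per_G(\beta)$ to $\sym_G(\beta)$. For an adapted generating function $G$ over $W$, we have $\cN_I(W)=\per_G(N_G)$. For $I\to J$, the map $\hat\cP_J\to\hat\cP_I|_{X_J}$ takes $\cN_J$ into $\cN_I$, compatibly with symbols.
\end{prop}
\begin{pf}
For adapted $G$, a form with period zero has symbol in $\bigcap V^\alpha S=0$. Together with Lemma~\ref{invariant}, this shows that $\sym$ is well-defined. Its kernel is $\hbar\cN_I$. As $\hbar$ is injective, the kernel on $\cN_I(W)$ is $\hbar\,\cN_I(W)$.

Let $s\in\cN_I(W)$. Since $\sym_G$ is onto, we can find successively $\beta_0,\beta_1,\ldots$ with
$$s-\sum_{j<k}\hbar^j\per_G(\beta_j)\in\hbar^k\cN_I(W)\subset V^k\,.$$
Then $s=\per_G(\sum\hbar^j\beta_j)$.

For the last claim, set the extra variables equal to zero in a generating function for $\cX_J$. This gives a generating function for $\cX_I$, and the operation commutes with periods and symbols.
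\end{pf}

\subsection{Conclusions}

\subsubsection*{The Hodge theorem}

\begin{thm}\label{main}
Let $\XX$ be an oriented $(-1)$-shifted symplectic derived Deligne-Mumford stack. Suppose that its truncation $X$ is a proper scheme, or is proper with projective coarse moduli space. Then $H^k(\XX,K^{1/2})$ has a finite filtration $V$, with isomorphisms
$$\rho:\gr_V^{\,n/2-p}H^k(\XX,K^{1/2})\stackrel{\sim}{\longrightarrow}H^k_p\,,\qquad p\in\qq\,.$$
Once the dimension $n$ of the charts is fixed, $V$ and $\rho$ are independent of all choices. In particular,
$$\dim H^k(\XX,K^{1/2})=\dim H^k(X,\cP)\qquad\text{for all $k$.}$$
\end{thm}
\begin{pf}
The terms $\hbar^j\cN_I\otimes\Lambda^j$ form a subcomplex of $\Kos(\eta;\hat\cP_I)$, isomorphic to $\Kos(\xi;\cN_I)$. Applying $\check C$ and Proposition~\ref{lattice}, we get maps of complexes
$$\bar B\stackrel{\sym}{\longleftarrow}B\subset\prod_{\alpha\ge0}C^\alpha\,.$$
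Give $B$ the induced filtration $V$, and $\bar B$ the image filtration. By Lemma~\ref{fund},
$$\gr_V^\alpha B=F_0C^\alpha\,,\qquad\gr_V^\alpha\bar B=\gr_0^FC^\alpha\,,$$
and $\bar B$ is separated and complete. By Proposition~\ref{strict}, $H^k(\gr_V^\alpha\bar B)=\gr^F_0H^k(C^\alpha)$. This vanishes for large $\alpha$, so $V^\gamma\bar B$ is acyclic for large $\gamma$. In view of Corollary~\ref{coherent}, we must show that the spectral sequence of the finitely filtered complex $\bar B/V^\gamma$ degenerates at $E_1$.

By Proposition~\ref{strict}, any class in $H^k(\gr_0^FC^\alpha)$ comes from a cocycle $c\in F_0C^\alpha$. Lift $c$ to $b\in V^\alpha B$. Then $db\in V^\lambda B$, for some $\lambda>\alpha$. The differential of $\prod C^\alpha$ preserves each factor. So the component $(db)_\lambda\in F_0C^\lambda$ equals $d(b_\lambda)$, and is a coboundary in $C^\lambda$. By Proposition~\ref{strict} again, it equals $dc'$ with $c'\in F_0C^\lambda$. Subtracting from $b$ a lift of $c'$ to $V^\lambda B$, we increase $\lambda$. After finitely many steps $db\in V^\gamma B$. Then $\sym(b)$ is a cocycle of $V^\alpha\bar B/V^\gamma\bar B$ which lifts our class. This proves the degeneration.

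Finally, any two choices of cover, embeddings and system $\cX_I$ are contained in a third. Indeed, take the disjoint union of the two covers, and continue the induction of Proposition~\ref{system} over the mixed words. Restriction to either choice gives filtered quasi-isomorphisms of the complexes $\bar B$ and $C^\alpha$, compatible with the above identifications.
\end{pf}

The symplectic form cannot be weakened to a symmetric obstruction theory.

\begin{ex}\label{fail}
Let $X$ be an abelian threefold and $0\ne e\in H^2(X,\O_X)$. Put $\mathbf Y=X\times\spec\cc[y_1,y_2]$, with $\deg y_i=-1$. Let $\mathbf Z$ be the derived zero locus of the function $g=e\,y_1y_2\in H^0(\mathbf Y,\O)$. Its truncation is $X$, and its canonical bundle is trivial. Since $g$ is quadratic in $y$, its differential vanishes in $L_{\mathbf Y}|_X$. So $\mathbf Z$ induces the standard symmetric obstruction theory $\Omega_X\oplus\O^3[1]\cong\Omega_X\oplus T_X[1]$.

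Multiplication by $g$ has rank $2$ on the $32$-dimensional space $H^\ast(\mathbf Y,\O)$. Hence $H^\ast(\mathbf Z,\O)$ has dimension $60$, whereas the Betti numbers of $X$ add up to $64$.
\end{ex}

\subsubsection*{Application to Lagrangian intersections}

\begin{cor}\label{lagr}
Let $Y$, $Z$ be smooth closed Lagrangians in a smooth symplectic variety of dimension $2r$, with square roots of their canonical bundles. If $X=Y\cap Z$ is proper, then
$$\dim\Ext^{r+k}(K_Y^{1/2},K_Z^{1/2})=\dim H^k(X,\cP)\qquad\text{for all $k$.}$$
\end{cor}
\begin{pf}
The normal bundle of $Y$ is $\Omega_Y$, so the derived dual of $K_Y^{1/2}$ on the ambient variety is $K_Y^{1/2}[-r]$. The group on the left is therefore $H^k(\XX,K_Y^{1/2}\otimes K_Z^{1/2})$, where $\XX$ is the derived intersection.
\end{pf}

\subsubsection*{A vanishing theorem}

For shifted cotangent bundles, the following is the theorem of Kodaira-Akizuki-Nakano.

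\begin{cor}\label{kodaira}
Let $X$ be a projective scheme, and let $A$ be a line bundle on $\XX$ whose restriction to $X$ is ample. Then $H^k(\XX,K^{1/2}\otimes A)=0$ for $k>0$, and $H^k(\XX,K^{1/2}\otimes A^{-1})=0$ for $k<0$.
\end{cor}
\begin{pf}
Line bundles on affine derived schemes glue along the fibre products of Lemma~\ref{fibre}, and lift along nilpotent thickenings. So the induction of Proposition~\ref{system} extends $A$ to compatible line bundles $A_I$ on the $\cX_I$. As in Corollary~\ref{coherent}, the complex $\check C(\Kos(\xi;S_I\otimes A_I^{\pm1}))$ computes the groups in question. By Lemma~\ref{fund}, it has a complete filtration whose graded pieces compute the cohomology of $\gr^F_0\DR(\cP^\alpha)\otimes A^{\pm1}|_X$. Saito's vanishing theorem \cite[2.33]{Sa90} says that this cohomology is zero in degrees $\pm k>0$.
\end{pf}

\subsubsection*{Refined invariants}

\begin{cor}\label{torus}
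Let $X$ be complete. Suppose that $\cc^\ast$ acts on $\XX$ and on its orientation, with $t^\ast\omega\simeq t^w\omega$. Then $t^\ast$ preserves $V$, and acts on $\gr_V^{\,n/2-p}H^k(\XX,K^{1/2})$ by $t^{-wp}$. In particular, the equivariant Euler characteristic is
$$\chi(\XX,K^{1/2})=\sum_{k,p}(-1)^k\dim H^k_p\;t^{-wp}\,.$$
\end{cor}
\begin{pf}
We first compare the constructions for $\omega$ and $c\,\omega$, where $c\in\cc^\ast$. For $c\,\omega$ we use the charts $(U,cf)$ and the generating functions $c\,G(u,\xi/c)$. The substitution $(\hbar,\xi)\mapsto(c\hbar,c\xi)$ gives filtered isomorphisms $\sigma:\cP^\alpha_{c\omega}\to\cP^\alpha_\omega$, which carry periods to periods. The generators $y_i$ are multiplied by $c$, so (\ref{S}) changes by the factor $c^{-n/2}$. Hence $V$ is the same for both forms, and $\sigma\rho_{c\omega}=c^{n/2}\rho_\omega$.

Choose a logarithm of $c$. Transport of Milnor fibres along the corresponding path gives an isomorphism $\tau:\cP_{c\omega}\to\cP_\omega$ of rational perverse sheaves. On $\cD$-modules, $\tau=c^{-\hbar\del_\hbar}\sigma$. This is the usual effect of rescaling a function on the comparison between $\gr_V$ and vanishing cycles \cite[3.4]{Sa88}.

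Now let $t=e^z$ and $c=e^{wz}$. By the independence of choices in Theorem~\ref{main}, $t^\ast$ preserves $V$, and $\rho_{c\omega}t^\ast=t^\ast\rho_\omega$. Thus $t^\ast$ acts on $\gr_V^\alpha$ as $c^{\,\hbar\del_\hbar-n/2}\,\tau t^\ast$ acts on $\gr_0^FH^k(C^\alpha)$. The operator $\tau t^\ast$ commutes with $\hbar\del_\hbar$. Its eigenvalues are algebraic numbers, as it is an automorphism of the rational vector space $H^k(X,\cP)$.

So if $\ell$ is a weight of $\cc^\ast$ on $\gr_V^\alpha$, the number $e^{z(\ell-w(\alpha-n/2))}$ is algebraic for every $z\in\cc$. This forces $\ell=w(\alpha-n/2)$.
\end{pf}

\begin{rmk}
We have not treated Artin stacks, or compact analytic spaces. In the analytic case some K\"ahler hypothesis is necessary, as (\ref{hodge}) already fails for the shifted cotangent bundle of the Iwasawa manifold.
\end{rmk}

\end{document}
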